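\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\EDIT}{\mathrm{EDIT}}
\newcommand{\LCS}{\mathrm{LCS}}
\newcommand{\CROSS}{\mathrm{CROSSING}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\row}{\mathrm{row}}

\title{Edit Distance Needs Nearly Quadratic Time\\
(unless quantified Boolean formulas\\ can be evaluated exponentially faster)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backurs and Indyk proved that an $O(N^{2-\delta})$-time algorithm for edit distance would beat exhaustive search for CNF satisfiability by an exponential factor. Later work extended this conclusion to the satisfiability of general formulas.

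We extend it to \emph{quantified} Boolean formulas with any number of alternations. Such an algorithm, even for binary strings, would evaluate every quantified formula with $n$ variables and size $s$ in time $2^{(1-\delta^2/4)n}s^{O(1)}$. The same method reduces formula satisfiability to binary edit distance on strings of length $\sqrt{2^n s n}\,(\log s)^{O(1)}$, for $n\le s\le 2^n$. Hence time $N^2/\log^{5+\epsilon}N$ would already give a new satisfiability algorithm. Finally, under the Strong Exponential Time Hypothesis, a $(1+N^{-\gamma})$-approximation requires time $N^{1+\gamma-o(1)}$ for every $0<\gamma\le1$.
\end{abstract}

\section{Introduction}

The edit distance of two strings counts the fewest single-symbol insertions, deletions and substitutions that turn one into the other. For strings of total length $N$ over a fixed alphabet, the $O(N^2/\log^2N)$ bound of Masek and Paterson~\cite{MP} has stood since 1980. Backurs and Indyk~\cite{BI} showed that time $O(N^{2-\delta})$ would refute the Strong Exponential Time Hypothesis (SETH)~\cite{IP}. The same holds for the longest common subsequence (LCS) and for binary strings~\cite{ABV,BK}. Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW} weakened the hypothesis: time $O(N^{2-\delta})$ would give $2^{(1-\epsilon)n}$-time satisfiability algorithms for formulas of size $2^{o(n)}$, and thus for circuits of depth $o(n)$ and nondeterministic branching programs of size $2^{o(\sqrt n)}$.

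In those reductions, an alignment searches a table of all assignments for a single satisfying one. In this paper the whole alignment takes part in the computation. We obtain three results. Each holds for binary strings, and for LCS as well as edit distance.

\begin{itemize}
\item \textbf{Quantified formulas} (Theorem~\ref{th:main}). If edit distance is computable in time $O(N^{2-\delta})$, then every quantified Boolean formula (QBF) with $n$ variables and size $s$ can be evaluated in time $2^{(1-\delta^2/4)n}s^{O(1)}$. The reduction is deterministic and the quantifier prefix is arbitrary.

The quadratic lower bound therefore rests on the exact complexity of the standard PSPACE-complete problem. This hypothesis follows from SETH and from each of the satisfiability hypotheses above, and we know of no converse. For comparison, the randomized algorithms of Santhanam and Williams~\cite{SW} for $q$ quantifier blocks save a factor of $2^{\Omega(q)}$, or $2^{n^{1/(q+1)}}$ for polynomial-size CNFs.

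\item \textbf{Shorter strings} (Theorem~\ref{th:short}). Satisfiability of a formula of size $s$, where $n\le s\le2^n$, reduces to strings of length $\sqrt{2^nsn}\,(\log s)^{O(1)}$. The earlier bound for edit distance was $2^{n/2}s^{c}$ with a large constant $c$~\cite{AHVW}. Abboud and Bringmann~\cite{AB} reached $2^{n/2}s^{1+o(1)}$ for LCS over growing alphabets, and asked how efficient a reduction to edit distance can be. Our bound matches theirs for linear-size formulas and is smaller when $s\ge n^{1+\Omega(1)}$.

It follows that shaving a factor of $\log^{5+\epsilon}N$ from the quadratic time gives a nontrivial satisfiability algorithm for formulas of more than cubic size. The corresponding exponent was $7+\epsilon$ for LCS over growing alphabets, and of the order of a thousand for edit distance.

\item \textbf{Approximation} (Theorem~\ref{th:approx}). Under SETH, a $(1+\epsilon)$-approximation with $\epsilon=N^{-\gamma}$ requires time $N^{1-o(1)}/\epsilon$, for every $0<\gamma\le 1$. Padding hard exact instances gives only $\epsilon^{-2+o(1)}$, which says nothing for $\gamma\le1/2$. For fixed $\epsilon$, Mao and Rubinstein~\cite{MR} saved a quasi-polynomial factor over quadratic time, and a recent preprint~\cite{OAI} gives time $N^{1+o(1)}$. Under randomized SETH, that running time is impossible for every polynomially small $\epsilon$.
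\end{itemize}

\paragraph{Our techniques and related work}
We go through an intermediate problem, $\CROSS$. A walk descends through the rows of a grid, moves by at most one lane per row, and must avoid closed cells. Its reduction to edit distance uses guards and separators as in~\cite{BI,BK}, and recursive AND/OR gadgets as in~\cite{AHVW}. The new property is that the alignments meeting a simple counting bound follow exactly the legal walks.

To evaluate a QBF, we handle the two values of a variable either in consecutive groups of rows or in neighboring groups of lanes. The first choice works for both quantifiers, and the second for existential ones. A constant-factor loss per quantifier would cancel the savings. We arrange for the losses to add up instead, so that their total is only a polynomial factor. The shorter strings come from running many assignments in neighboring lanes against one copy of the formula.

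Several earlier ideas are related. Buhrman, Patro and Speelman~\cite{BPS} used the cost of an entire alignment path to prove a quantum lower bound, and Ambainis et al.~\cite{Amb} embedded many instances of a problem side by side in a directed grid. Abboud and Vassilevska Williams~\cite{AV} placed the input formula in only one of the two strings. Satisfiability of exponentially large circuits was studied by Williams~\cite{Wil}. Our asymmetric treatment of $0$ and $1$ is similar in spirit to Gorbachev's hardness result for asymmetric binary edit costs~\cite{Gor}.

\paragraph{Remaining questions}
We obtain the saving $\delta/2-o(1)$, as for satisfiability, when the quantifier prefix has deficit $o(n)$ in the sense of Section~\ref{sec:qbf}. For general prefixes we prove only $\delta^2/4$. We do not handle general circuits or branching programs of size $2^{o(n)}$. A gap remains between the exponent $5$ and the exponent $2$ of Masek and Paterson, and we have no algorithm matching the approximation bound for $0<\gamma<1$.

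\section{Preliminaries}

\paragraph{Edit distance}
All strings are binary, and $\#_c(x)$ is the number of occurrences of $c$ in $x$. A \emph{matching} between $x$ and $y$ is an order-preserving pairing of some positions of $x$ with positions of $y$ that hold the same symbols. The largest size of a matching is $\LCS(x,y)$. A symbol is \emph{lost} if it is an unmatched $0$ of $x$ or an unmatched $1$ of $y$. Each matched pair saves exactly one symbol, so the fewest symbols that a matching can lose is
\[
\loss(x,y):=\#_0(x)+\#_1(y)-\LCS(x,y).
\]
An \emph{embedding} is a strictly increasing map from \emph{all} positions of $x$ to positions of $y$. Its pairs of equal symbols form a matching. Let $\loss^+(x,y)$ be the fewest symbols lost by an embedding, or $\infty$ if $|x|>|y|$.

\begin{observation}\label{ob:sandwich}
$0\le\loss(x,y)\le\EDIT(x,y)-\#_0(y)+\#_0(x)\le\loss^+(x,y)$.
\end{observation}
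\begin{proof}
When $x$ is edited into $y$, the symbols of $y$ that no operation touches form a common subsequence. Hence $\EDIT(x,y)\ge|y|-\LCS(x,y)$. An embedding with $k$ equal pairs gives $\EDIT(x,y)\le|y|-k$. Now substitute $|y|=\#_0(y)+\#_1(y)$.
\end{proof}

\begin{definition}
A pair $(x,y)$ \emph{represents} a statement if $\loss^+(x,y)=0$ when the statement is true, and $\loss(x,y)\ge1$ when it is false.
\end{definition}

By Observation~\ref{ob:sandwich}, one computation of $\EDIT(x,y)$, or of $\LCS(x,y)$, decides the represented statement.

\paragraph{Formulas}
A formula is a binary tree of $\wedge$ and $\vee$ gates whose leaves are literals or constants. Its size is the number of leaves. We use two standard facts. A formula of size $\sigma$ can be converted in polynomial time to an equivalent one of depth $O(\log\sigma)$~\cite{Spira}. Comparison of binary numbers, each bit of their difference, and selection of an indexed entry from a table have polynomial-size formulas, constructible in polynomial time.

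\paragraph{The $\CROSS$ problem}
A \emph{diagram} $D$ is a sequence of \emph{rows} $D_1,\dots,D_T\subseteq\mathbb Z$. Lane $r$ is \emph{open} in row $t$ if $r\in D_t$, and \emph{closed} otherwise. A \emph{walk} is an integer sequence $r_1,\dots,r_T$ with $|r_{t+1}-r_t|\le1$. It is a \emph{crossing} if $r_t\in D_t$ for all $t$. The problem asks whether a crossing exists. We call $2t+r$ the \emph{column} of the cell $(t,r)$.

\begin{definition}
A diagram is \emph{$\sigma$-local} if it comes with a formula $G$ of size at most $\sigma$ and bit strings $\col(j)$ and $\row(t)$, called labels, such that for all $t$ and $r$,
\[
r\in D_t\iff G(\col(2t+r),\row(t))=1.
\]
\end{definition}

\paragraph{Simplifying assumptions}
We assume $\sigma\ge2$, and that an input formula with $n$ variables has size $s\ge n\ge2$. Logarithms are binary. Bit $p$ of an integer $c$, possibly negative, is $\lfloor c/2^p\rfloor\bmod2$. Running times of string algorithms are measured in $N=|x|+|y|$. All reductions are deterministic. They also apply to bounded-error algorithms, by repeating each call $O(n)$ times.

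\section{Reductions}

\subsection{Route gadgets}

Let $X_1,\dots,X_M$ and $Y_1,\dots,Y_m$ be strings, possibly empty, of length at most $\ell$, where $\ell\ge1$. For a string $W$ let $\widehat W=1^{4\ell}\,W\,1^{4\ell}$; the two added runs are its \emph{guards}. With $Z=0^{20\ell}$ and $Z'=0^{78\ell}$, the \emph{route gadget} is the pair
\[
x=Z\,\widehat X_1\,Z\,\widehat X_2\,Z\cdots Z\,\widehat X_M\,Z,
\qquad
y=Z'\,\widehat Y_1\,Z'\,\widehat Y_2\,Z'\cdots Z'\,\widehat Y_m\,Z'.
\]
Its total length is $O((M+m)\ell)$. A \emph{route} is a sequence $f(0),\dots,f(m+1)$ with $f(0)=0$, $f(m+1)=M+1$ and $f(i+1)-f(i)\in\{1,2,3\}$.

\paragraph{Intuition behind the construction}
The ones of $\widehat Y_i$ need partners. Taking them from two different blocks of $x$ would lose almost all of a separator $Z$, so $\widehat Y_i$ chooses a single block. The zeros between consecutive chosen blocks must then be absorbed by one copy of $Z'$. That copy has room for two skipped blocks with their separators, but not for three.

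\subsubsection{Properties of the route gadgets}

\begin{theorem}\label{th:route}
The route gadget has the following properties.
\begin{enumerate}
\item[(a)] $\loss^+(x,y)\le\sum_{i=1}^m\loss^+(X_{f(i)},Y_i)$ for every route $f$.
\item[(b)] $\loss(x,y)\ge\sum_{i=1}^m\min_j\loss(X_j,Y_i)$.
\item[(c)] If $\loss(x,y)=0$, then some route $f$ has $\loss(X_{f(i)},Y_i)=0$ for all $1\le i\le m$.
\end{enumerate}
\end{theorem}
\begin{proof}
Combine Lemmas~\ref{le:upper} and~\ref{le:lower}.
\end{proof}

\begin{lemma}\label{le:upper}
Property (a) holds.
\end{lemma}
\begin{proof}
Map the guards of $\widehat X_{f(i)}$ onto those of $\widehat Y_i$, and embed $X_{f(i)}$ optimally in $Y_i$. The rest of $x$ consists of $m+1$ pieces. Each has at most three separators and two blocks, so its length is at most $3\cdot20\ell+2\cdot9\ell=78\ell$. Embed it in the corresponding copy of $Z'$. This matches all its zeros. Symbols are therefore lost only inside the pairs $(X_{f(i)},Y_i)$.
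\end{proof}

\begin{lemma}\label{le:lower}
Properties (b) and (c) hold.
\end{lemma}
\begin{proof}
Fix a maximum matching. Let $I_i$ be the smallest interval of $x$ containing the partners of all matched symbols of $\widehat Y_i$. These intervals are disjoint and occur in order. Every matched symbol of $I_i$ has its partner in $\widehat Y_i$. Let $\lambda_i$ count the lost symbols in $I_i$ and $\widehat Y_i$. Then $\loss(x,y)\ge\sum_i\lambda_i$.

Suppose that $\lambda_i\le2\ell$. Both guards of $\widehat Y_i$ then contain a matched symbol, so $I_i$ begins and ends with a $1$. Since $\widehat Y_i$ has at most $\ell$ zeros, $I_i$ has at most $3\ell$ zeros. It cannot contain a whole separator, so it lies within one block $\widehat X_j$. It contains at least $8\ell-2\ell=6\ell$ ones, whereas $\widehat X_j$ with one guard removed has length at most $5\ell$. Thus $I_i$ meets both guards of $\widehat X_j$, and in particular contains all zeros of that block. It follows that
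\[
\lambda_i\ge\loss(\widehat X_j,\widehat Y_i)=\loss(X_j,Y_i).
\]
The equality holds because adding the same first or last symbol to two strings increases their LCS by exactly one.

If $\lambda_i>2\ell$, then $\lambda_i\ge\loss(X_j,Y_i)$ for every $j$, since $|X_j|+|Y_i|\le2\ell$. This proves (b).

Now let $\loss(x,y)=0$. Every $\lambda_i$ is zero. Let $f(i)$ be the index $j$ found above, and put $f(0)=0$ and $f(m+1)=M+1$. Two disjoint intervals cannot both meet both guards of one block, so $f$ is strictly increasing. Suppose that $f(i+1)-f(i)\ge4$. The corresponding gap in $x$ then contains at least $80\ell$ zeros, all matched. Their partners must lie in a single copy of $Z'$, which has length $78\ell$. This is impossible, so $f$ is a route.
\end{proof}

\subsection{Reducing $\CROSS$ to $\EDIT$}

\begin{theorem}\label{th:sim}
Given a $\sigma$-local diagram $D$ with $T$ rows and an integer $w\ge1$, one can construct strings $x,y$ of total length $(T+w)\sigma^{O(1)}$ such that:
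\begin{enumerate}
\item[(a)] $\loss^+(x,y)\le|\{t:r_t\notin D_t\}|$ for every walk within the lanes $[0,w]$;
\item[(b)] $\loss(x,y)$ is at least the number of empty rows of $D$;
\item[(c)] if $D$ has no crossing, then $\loss(x,y)\ge1$.
\end{enumerate}
The construction takes time $(T+w)\sigma^{O(1)}$, plus the time to compute $O(T+w)$ labels.
\end{theorem}

The proof needs a gadget for a single cell.

\begin{lemma}\label{le:cell}
For a formula $G(\xi,\eta)$ of size at most $\sigma$, there are strings $X(\xi)$ and $Y(\eta)$, computable in time $\sigma^{O(1)}$, with
\[
\loss(X(\xi),Y(\eta))=\loss^+(X(\xi),Y(\eta))=1-G(\xi,\eta).
\]
\end{lemma}
\begin{proof}
Balance $G$ to depth $O(\log\sigma)$. We build a representing pair for each subformula, keeping the length of its second string independent of $\eta$. In each route gadget, $\ell$ is a length bound fixed independently of $\xi$ and $\eta$.

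\textbf{Leaves.} For a constant or a literal of $\xi$, let $Y=1$. Let $X=1$ if the leaf is true, and let $X$ be empty otherwise. For a literal of $\eta$, let $X$ be empty. Let $Y=0$ if the leaf is true, and $Y=1$ otherwise. Both losses are $0$ for a true leaf and $1$ for a false leaf.

\textbf{AND gates.} Let the children have pairs $(X_1,Y_1)$ and $(X_2,Y_2)$. Take the route gadget with $M=m=2$. Its only route is the identity, so it represents the conjunction by Theorem~\ref{th:route}.

\textbf{OR gates.} Put $W_i=1^{|Y_i|}$, so that $\loss^+(W_i,Y_i)=0$. Apply the AND construction to the lists $(X_1,W_2)$ and $(Y_1,Y_2)$, obtaining $(X',Y')$. Apply it with the same $\ell$ to $(W_1,X_2)$ and $(Y_1,Y_2)$, obtaining $(X'',Y')$. Now take the route gadget for the lists $(X',X'')$ and $(Y')$. Its two routes choose $X'$ and $X''$, respectively. Hence it represents the disjunction, and its $\loss^+$ is at most $\min_i\loss^+(X_i,Y_i)$.

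Lengths grow by a constant factor per level, so they are $\sigma^{O(1)}$. Finally, apply the construction to $G\vee0$. The last bound in the OR case then gives $\loss^+\le1$ on every input.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sim}]
Add $w$ completely open rows before $D$ and $w$ after it, so that rows are numbered $1-w,\dots,T+w$. This takes one more bit in the row label and one more OR gate in $G$. Put $m=T+2w$ and $M=2m+1$. Using Lemma~\ref{le:cell}, form the route gadget for
\[
X_j=X(\col(j-2w)),\qquad Y_i=Y(\row(i-w)).
\]
Both losses of the pair $(X_{2i+r},Y_i)$ are $0$ if lane $r$ is open in row $i-w$, and $1$ otherwise.

A sequence $f$ is a route exactly when $f(i)-2i$ starts at $0$, ends at $0$, and changes by at most one per step. Every route thus gives a walk in $D$. Conversely, every walk within $[0,w]$ extends through the added rows to a route. The three claims now follow from the three parts of Theorem~\ref{th:route}.
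\end{proof}

\subsection{Chain gadgets}

We next compute with diagrams. A diagram has \emph{pitch} $\pi$ and \emph{margin} $\mu\ge1$ if every open lane $r$ satisfies $\mu\le(r\bmod\pi)\le\pi-\mu$. \emph{Strip} $u\in\mathbb Z$ consists of the lanes $u\pi,\dots,u\pi+\pi-1$. Lanes divisible by $\pi$ are closed, so a crossing stays in one strip. Let $\val_u(D)$ be $1$ if $D$ has a crossing in strip $u$, and $0$ otherwise. A \emph{$\pi$-pattern} is the $\pi$-periodic extension of a union of at most two intervals in $[0,\pi)$.

\begin{lemma}\label{le:chain}
Let $D^1,\dots,D^q$ have pitch $\pi$ and margin $\mu+2$, where $\mu\ge1$ and $2\mu+4\le\pi$. Let $\circ_2,\dots,\circ_q\in\{\wedge,\vee\}$. There is a diagram $D$, their \emph{chain}, with pitch $\pi$ and margin $\mu$, such that for every $u$,
\[
\val_u(D)=\bigl(\cdots(\val_u(D^1)\circ_2\val_u(D^2))\cdots\bigr)\circ_q\val_u(D^q).
\]
The rows of each $D^i$ occur consecutively in $D$, each united with a $\pi$-pattern. The remaining $q(2\pi+1)+2$ rows are $\pi$-patterns.
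\end{lemma}
\begin{proof}
We describe one strip, numbering its lanes from $0$. Put
\[
L=\mu,\qquad R=\pi-\mu,\qquad A=[L,R-2]\cup\{R\},\qquad B=\{L\}\cup[L+2,R].
\]
The open lanes of each $D^i$ lie in the \emph{middle} $[L+2,R-2]$. Set $\circ_1=\vee$. The first row of $D$ is $\{L\}$ and the last is $\{R\}$. Between them are $q$ stages, where stage $i$ has the following rows, in order:
\[
\begin{array}{lllll}
\text{if }\circ_i=\vee: & \pi\text{ copies of }A, & D^i\cup\{L,R\}, & \pi\text{ copies of }B, & \{L,R\};\\[2pt]
\text{if }\circ_i=\wedge: & \pi\text{ copies of }B, & D^i\cup\{L\}, & \pi\text{ copies of }B, & \{L,R\}.
\end{array}
\]
The unions are taken row by row. Lane $L$ is reachable from the first row throughout all stages. We claim that $R$ is reachable at the end of stage $i$ if and only if the expression formed by the first $i$ values is true. Before stage $1$, lane $R$ is not reachable.

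\textbf{Case 1: $\circ_i=\vee$.} The copies of $A$ make the whole middle reachable from $L$. They do not change whether $R$ is reachable, because $R-1$ is closed. During the rows of $D^i$, both $L+1$ and $R-1$ are closed. So some middle lane is reachable in the last of these rows exactly when $\val_u(D^i)=1$. The copies of $B$ connect the middle to $R$ and keep $L$ separate. Thus $R$ ends up reachable exactly when it was reachable before or $\val_u(D^i)=1$.

\textbf{Case 2: $\circ_i=\wedge$.} The first copies of $B$ make the whole middle reachable if $R$ was reachable, and none of it otherwise. During the rows of $D^i$, lane $R$ is closed and $L$ stays separate. Thus $R$ ends up reachable exactly when it was reachable before and $\val_u(D^i)=1$.

The claim for $i=q$ proves the lemma.
\end{proof}

Chains evaluate any formula in few lanes if the larger subformula always goes first. This is the evaluation order of Sethi and Ullman~\cite{SU}.

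\begin{lemma}\label{le:formula}
Let $F$ have size $s$, and let $\pi\ge4\log s+2$ be even. Assign to each leaf a diagram with $k$ rows whose open lanes are all congruent to $\pi/2$ modulo $\pi$. Nested chains yield a diagram with pitch $\pi$, margin $\pi/2-2\lfloor\log s\rfloor$ and $O(s(k+\pi))$ rows. Its value in each strip is obtained by applying the gates of $F$ to the values of the leaf diagrams in that strip. The positions of its rows and the added patterns do not depend on the contents of the leaf diagrams.
\end{lemma}
\begin{proof}
For $s=1$, use the leaf diagram. Otherwise, descend from the root to a leaf, always choosing a child of largest size. Then $F$ is a chain of that leaf and the subformulas hanging off this path, taken from the bottom up. Each item has size at most $s/2$. By induction, its diagram has margin $\pi/2-2\lfloor\log s\rfloor+2$, so Lemma~\ref{le:chain} applies. A chain of $q\ge2$ items accounts for $q-1$ gates. All chains together therefore have at most $2s$ items and add $O(s\pi)$ rows.
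\end{proof}

\subsection{Reducing QBF to $\CROSS$}\label{sec:qbf}

Consider
\[
\Phi=Q_nz_n\cdots Q_1z_1\;F(z_1,\dots,z_n),
\]
where $F$ has size $s$ and the variables are numbered \emph{from the inside}. Let $S_i$ be the number of existential quantifiers minus the number of universal quantifiers among $Q_1,\dots,Q_i$, with $S_0=0$. Put $g_i=\max_{0\le h\le i}S_h-S_i$. The \emph{deficit} of $\Phi$ is $g=g_n$. For example, a purely existential prefix has deficit $0$, and a strictly alternating prefix has deficit at most $1$.

\begin{theorem}\label{th:qbf}
A pair of binary strings representing $\Phi$ can be constructed with total length and running time $2^{(n+g)/2}s^{O(1)}$.
\end{theorem}

We classify $z_1,\dots,z_n$, in this order, as \emph{row variables} or \emph{lane variables}. Let $a_i$ and $e_i$ count the row and lane variables, respectively, among $z_1,\dots,z_i$. Declare $z_i$ a lane variable if $Q_i=\exists$ and $e_{i-1}<a_{i-1}$. Otherwise it is a row variable.

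\begin{proof}[Proof of Theorem~\ref{th:qbf}]
Apply Theorem~\ref{th:sim} to the diagram of Lemma~\ref{le:qbf} below, and bound $a_n$ by Lemma~\ref{le:count}.
\end{proof}

\begin{lemma}\label{le:count}
We have $e_i\le a_i$ for all $i$, and $a_n\le(n+g+1)/2$.
\end{lemma}
\begin{proof}
The first claim is immediate from the rule. We prove $a_i-e_i\le g_i+1$ by induction. A universal quantifier increases both sides by one. An existential quantifier gives $g_i=\max(g_{i-1}-1,0)$, while the left side either decreases by one or changes from $0$ to $1$. The inequality is preserved in each case. Now use $a_n+e_n=n$.
\end{proof}

\begin{lemma}\label{le:qbf}
There are an $s^{O(1)}$-local diagram $D$ with $O(n^22^{a_n})$ rows and an integer $w=O(n2^{a_n})$ with the following properties. If $\Phi$ is true, then $D$ has a crossing within $[0,w]$. If $\Phi$ is false, then $D$ has no crossing. Each label is computable in time $n^{O(1)}$.
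\end{lemma}
\begin{proof}
Let $P$ be the smallest power of two with $P\ge4n+2$. Put $\pi_i=P2^{e_i}$ and $\mu_i=2(n-i)+1$. In lane $r$, give each lane variable $z_h$ the value $\lfloor r/\pi_{h-1}\rfloor\bmod2$. For $h>i$, this value is constant on every strip of pitch $\pi_i$.

For each $i$ and each assignment $\alpha$ to the row variables among $z_{i+1},\dots,z_n$, we build a diagram $D^{i,\alpha}$ of pitch $\pi_i$ and margin $\mu_i$ such that
\begin{equation}\label{eq:inv}
\val_u(D^{i,\alpha})=Q_iz_i\cdots Q_1z_1\,F.
\end{equation}
On the right, the free row variables are set by $\alpha$, and the free lane variables take their values in strip $u$.

The diagram $D^{0,\alpha}$ has one row. Lane $r$ is open if $r\equiv P/2\pmod P$ and $F$ is true under the values given by $\alpha$ and $r$. The margin condition holds because $P/2\ge\mu_0$. For $i\ge1$ there are two cases.

\textbf{Case 1: $z_i$ is a lane variable.} Let $D^{i,\alpha}=D^{i-1,\alpha}$, now regarded as having pitch $\pi_i=2\pi_{i-1}$. The margin condition still holds. Each new strip consists of two old ones. They give $z_i$ the values $0$ and $1$ and agree on all later variables. The new strip has a crossing exactly when one of the two old strips does. Since $Q_i=\exists$, this gives~\eqref{eq:inv}.

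\textbf{Case 2: $z_i$ is a row variable.} Take the two diagrams at level $i-1$ that extend $\alpha$ by $z_i=0$ and $z_i=1$. Form their chain, using $\vee$ if $Q_i=\exists$ and $\wedge$ if $Q_i=\forall$. Lemma~\ref{le:chain} applies because $\pi_i=\pi_{i-1}$, $\mu_{i-1}=\mu_i+2$ and $2\mu_i+4\le4n+2\le\pi_i$. It gives~\eqref{eq:inv}.

Let $D$ be the diagram at level $n$, and let $w=\pi_n$. By~\eqref{eq:inv}, every strip of $D$ has the truth value of $\Phi$. This proves the claims about crossings.

\textbf{Size.} The number $T_i$ of rows at level $i$ is independent of $\alpha$. In Case 1, neither $T_i$ nor $a_i$ changes. In Case 2, we have $T_i=2T_{i-1}+4\pi_i+4$ and $a_i=a_{i-1}+1$. Since $e_i\le a_i$, both cases give
\[
\frac{T_i}{2^{a_i}}\le\frac{T_{i-1}}{2^{a_{i-1}}}+4P+4.
\]
Hence $T_n=O(n^22^{a_n})$. Also $w\le P2^{a_n}$.

\textbf{Locality.} By Lemma~\ref{le:chain}, a row of $D$ is a union of at most one $\pi_i$-pattern for each $i$ and at most one row $D^{0,\alpha}$. Let $\row(t)$ list the interval endpoints of these patterns, a flag for the presence of $D^{0,\alpha}$, the assignment $\alpha$, and $2t\bmod\pi_n$. It is found in time $n^{O(1)}$ by descending the recursion with the numbers $T_i$. Let $\col(j)=j\bmod\pi_n$.

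Subtraction recovers the bits of $r\bmod\pi_n$, where $r=j-2t$. These include the bits of every $r\bmod\pi_i$ and the values of all lane variables. Membership in the row now takes $O(n)$ comparisons and one evaluation of $F$. Substituting the subtraction formulas at the leaves gives a formula of size $s\cdot n^{O(1)}$.
\end{proof}

It remains to deal with prefixes of large deficit. This yields our main result.

\begin{theorem}\label{th:main}
Let $0<\delta\le1$. Suppose that $\EDIT$ or $\LCS$ of binary strings can be computed in time $O(N^{2-\delta})$. Then every quantified Boolean formula with $n$ variables and size $s$ can be evaluated in time
\[
2^{(1-\delta^2/4)n}\,s^{O(1)}.
\]
\end{theorem}
\begin{proof}
Let $\rho=\max_iS_i-\min_iS_i$, where $0\le i\le n$. Negating $\Phi$ exchanges the quantifiers and preserves the size. The deficits of $\Phi$ and $\neg\Phi$ are $\max_iS_i-S_n$ and $S_n-\min_iS_i$, which sum to $\rho$.

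\textbf{Case 1: $\rho\le\delta n/2$.} One of $\Phi$ and $\neg\Phi$ has deficit $g\le\delta n/4$. By Theorem~\ref{th:qbf}, we can evaluate it in time
\[
2^{(2-\delta)(n+g)/2}s^{O(1)}\le2^{n-\delta n/2+g}s^{O(1)}\le2^{(1-\delta/4)n}s^{O(1)}.
\]

\textbf{Case 2: $\rho>\delta n/2$.} Choose an index maximizing $S_i$ and an index minimizing it, and let $k$ be the larger of the two. Consecutive values of $S_i$ differ by one, so $k\ge\rho$. For any assignment to $z_{k+1},\dots,z_n$, either $Q_kz_k\cdots Q_1z_1F$ or its negation has deficit $0$. Evaluate these $2^{n-k}$ formulas using Theorem~\ref{th:qbf}, and combine the answers according to the outer quantifiers. The time is
\[
2^{n-k}\,2^{(2-\delta)k/2}s^{O(1)}=2^{n-\delta k/2}s^{O(1)}\le2^{(1-\delta^2/4)n}s^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Reducing satisfiability to $\CROSS$ with short labels}

So far, a single cell has evaluated all of $F$. To shorten the strings, we spread $F$ over many rows and use labels of only $O(\log s)$ bits.

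\begin{theorem}\label{th:short}
Let $F$ be a formula with $n$ variables and size $s$, where $n\le s\le2^n$. There is a pair of binary strings that represents the satisfiability of $F$ and has total length at most
\[
\sqrt{2^nsn}\;(\log s)^{O(1)}.
\]
It can be constructed in time $\sqrt{2^ns}\;n^{O(1)}$.
\end{theorem}
\begin{proof}
Put $k=\min\{n,\lceil(n+\log(sn))/2\rceil\}$. Write the formula as $F(a,\beta)$, where $a=(a_0,\dots,a_{k-1})$ and $\beta\in\{0,1\}^{n-k}$. Let $\pi$ be the smallest power of two with $\pi\ge4\log s+6$.

\textbf{Layout.} For each $\beta$, apply Lemma~\ref{le:formula} with leaf diagrams of $k$ rows, to be specified below. This gives a diagram $E^\beta$ with margin $3$ and $T_0=O(sn)$ rows. Let $D$ be the chain of all the $E^\beta$, with margin $1$ and every connective equal to $\vee$. It has $T=O(2^{n-k}sn)$ rows. Let $t_\beta$ be the index in $D$ of the first row of $E^\beta$. None of these numbers depends on the contents of the leaf diagrams.

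\textbf{Assignments.} Let $b$ be the least integer with $2^b\ge\max(2T_0,\pi)$. Let $p_0<\dots<p_{k-1}$ be the $k$ smallest integers that are at least $\log\pi$ and differ from $b$. An integer $c$ determines the assignment $a(c)$ whose $i$th entry is bit $p_i$ of $c$. Call $c$ \emph{safe} if its bit $b$ is zero. That zero stops carries:
\begin{equation}\label{eq:safe}
\text{if $c$ is safe and $0\le d<2^b$, then $c$ and $c+d$ agree in all bits above $b$.}
\end{equation}
For a column $j$, put $\iota(j)=\lfloor j/2\rfloor\bmod k$.

\textbf{Leaves.} Consider a leaf diagram in $E^\beta$, and one of its rows, with index $t$ in $D$. Only lanes $r\equiv\pi/2\pmod\pi$ may be open. For such a lane put $c=2t_\beta+r$. The lane is open unless one of the following holds:
\begin{itemize}
\item $c$ is not safe;
\item the leaf does not involve $a$ and is false under $\beta$;
\item the leaf is a literal of $a_i$, it is false under $a(c)$, and $\iota(2t+r)=i$.
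\end{itemize}
Over the $k$ rows of the leaf, $\iota(2t+r)$ takes every value in $\{0,\dots,k-1\}$. The leaf therefore has a crossing in lane $r$ exactly when $c$ is safe and the leaf is true under $(a(c),\beta)$. Consequently,
\[
\val_u(E^\beta)=1\iff c=2t_\beta+u\pi+\pi/2\text{ is safe and }F(a(c),\beta)=1.
\]

\textbf{Correctness.} If $F$ is unsatisfiable, then $D$ has no crossing. Suppose instead that $F(a,\beta)=1$. Put $w=2^{1+\max(b,p_{k-1})}$, so that $w=O(T_0+\pi2^k)$. As $u$ runs through $0,\dots,w/\pi-1$, the bits of $c$ in positions $\log\pi,\dots,\log w-1$ take all possible values. Some such $c$ is safe and has $a(c)=a$. Thus $D$ has a crossing within $[0,w]$.

\textbf{Locality.} Let $\col(j)$ consist of $j\bmod2^{b+1}$, the index $\iota(j)$, and the single bit $p_{\iota(j)}$ of $j$. Each row of $D$ is a $\pi$-periodic set, possibly united with a leaf row. Let $\row(t)$ contain the $\pi$-bit table of that set, $2t\bmod\pi$, and flags for the type of the row. For a leaf row it also contains $d=2(t-t_\beta)$, which is less than $2^b$. If the leaf does not involve $a$, add its value under $\beta$. If it is a literal of $a_i$, add its sign, $i$, and $p_i$. Both labels have $O(\log s)$ bits.

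From the labels of $t$ and $j=2t+r$, subtraction gives $r\bmod\pi$ and $c\bmod2^{b+1}$, since $c=j-d$. This determines membership in the periodic set, the safety of $c$, and bit $p_i$ of $c$ when $p_i<b$. When $p_i>b$, that bit matters only if $c$ is safe and $\iota(j)=i$. By~\eqref{eq:safe}, it is then the single bit stored in $\col(j)$. Openness is thus decided by a constant number of subtractions, comparisons and selections on $O(\log s)$ bits. Hence $D$ is $(\log s)^{O(1)}$-local.

\textbf{Size.} If $sn\le2^n$, then $2^k=\Theta(\sqrt{2^nsn})$ and $T+w=O(\sqrt{2^nsn}\log s)$. Otherwise $k=n$ and $s^2\ge sn>2^n$, so $n=O(\log s)$. In that case $T+w=O(sn\log s)$, and $sn\le\sqrt{2^nsn}\,\sqrt n$ because $s\le2^n$. Theorem~\ref{th:sim} gives the stated length in both cases. The common layout of the $E^\beta$ is computed once in time $s\cdot n^{O(1)}$, after which each label takes time $n^{O(1)}$.
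\end{proof}

For the second part of the next statement we use the machine model of~\cite{AB}. There, a satisfiability algorithm has words of $\Theta(\log n)$ bits, and spends time $n^{1+o(1)}$ to simulate one operation on words of $\Theta(n)$ bits.

\begin{corollary}
The following hold for both $\EDIT$ and $\LCS$ on binary strings.
\begin{enumerate}
\item[(a)] An $O(N^{2-\delta})$-time algorithm, with $0<\delta\le1$, decides satisfiability of formulas of every size $s\le2^n$ in time $(2^ns)^{1-\delta/2}n^{O(1)}$.
\item[(b)] An $O(N^2/\log^{5+\epsilon}N)$-time algorithm, with $\epsilon>0$, decides satisfiability of formulas of size $n^{3+\epsilon/2}$ in time $O(2^n/n^{\epsilon/3})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is immediate from Theorem~\ref{th:short}. In part (b), the length bound $N$ satisfies $N^2=2^nn^{4+\epsilon/2+o(1)}$ and $\log N=\Theta(n)$. Including the simulation of long words, the time is
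\[
2^n\,n^{4+\epsilon/2+o(1)}\cdot n^{-5-\epsilon}\cdot n^{1+o(1)}=2^n/n^{\epsilon/2-o(1)}.\qedhere
\]
\end{proof}

The conclusion of (b) would refute the hypothesis of~\cite{AB} that formulas of size $n^{3+\Omega(1)}$ admit no $2^n/n^{\Omega(1)}$-time satisfiability algorithm.

\subsection{Reducing satisfiability to approximating $\EDIT$}

A lane keeps its assignment from row to row. Repeating a row $\Delta$ times therefore creates a gap of $\Delta$ without using more lanes.

\begin{theorem}\label{th:approx}
Fix $0<\delta\le\gamma\le1$. Suppose that $\EDIT$ or $\LCS$ of binary strings can be estimated within additive error $N^{1-\gamma}$ in time $O(N^{1+\gamma-\delta})$. Then satisfiability of formulas with $n$ variables and size $s$ can be decided in time $2^{(1-\delta/2)n}s^{O(1)}$, and SETH is false. The same conclusion follows from a $(1+N^{-\gamma})$-approximation with this running time.
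\end{theorem}
\begin{proof}
Both quantities are at most $N$, so it suffices to treat additive error. Put $m=\lfloor\gamma n/(1+\gamma)\rfloor$ and $k=n-m$. Then $m\le\gamma k$. Let $\Delta=q2^{k-m}$, for a positive integer $q$ chosen below.

For each $\beta\in\{0,1\}^m$, take $\Delta$ identical rows in which lane $r$ is open exactly when $F(r\bmod2^k,\beta)=1$. Here the first argument is read as $k$ bits. The resulting diagram has $T=q2^k$ rows. With $\col(j)=j\bmod2^k$ and $\row(t)=(2t\bmod2^k,\beta)$, it is $s^{O(1)}$-local. Theorem~\ref{th:sim} with $w=2^k$ gives strings of total length $N\le Cq2^k$, where $C=s^{O(1)}$ is at least $1$ and independent of $q$.

If $F$ is unsatisfiable, all rows are empty and $\loss(x,y)\ge T$. If $F$ is satisfiable, some lane in $[0,w]$ is open in at least $\Delta$ rows. The walk that stays in this lane gives $\loss^+(x,y)\le T-\Delta$. By Observation~\ref{ob:sandwich}, an estimate of $\EDIT$ or $\LCS$ within $\Delta/3$ separates the two cases. Taking $q=\lceil(3C)^{1/\gamma}\rceil$ ensures this accuracy, because
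\[
N^{1-\gamma}\le Cq^{1-\gamma}2^{k-\gamma k}\le(q/3)\,2^{k-m}=\Delta/3.
\]
Since $k\le n/(1+\gamma)+1$, the total time is $2^{k(1+\gamma-\delta)}s^{O(1)}\le2^{(1-\delta/2)n}s^{O(1)}$.
\end{proof}

\end{document}
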